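# The Non-Commutative Grothendieck Problem Near Its Approximation Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Briët, Regev, and Saket proved that for every constant $\varepsilon>0$ the non-commutative Grothendieck problem is NP-hard to approximate to within $1/2+\varepsilon$. We show that for $d\times d$ matrices the threshold is $1/2+(\log d)^{-\Theta(1)}$. Unless $\mathsf{NP}\subseteq\mathsf{DTIME}(n^{O(\log\log n)})$, no polynomial-time algorithm achieves the factor $1/2+1/\sqrt{\log d}$, whereas the factor $1/2+\Omega(1/\log^2d)$ is achievable. For constant $\varepsilon$ our reduction runs in polynomial time and recovers their theorem. We also improve the approximation factor of Naor, Regev, and Vidick for the real and Hermitian variants from $1/(2\sqrt2)\approx0.354$ to $0.384-\varepsilon$.

## 1 Introduction

An instance of the *non-commutative Grothendieck problem* (NCG) is a sesquilinear form $T$ on the complex $d\times d$ matrices. The task is to compute
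$$\mathsf{OPT}(T)=\max_{A,B}|T(A,B)|,$$
where $A,B$ range over unitary matrices or, equivalently, over contractions. The problem has the semidefinite relaxation
$$\mathsf{SDP}(T)=\max\ \Re\sum_iT(X_i,X_i'),\qquad \sum_iX_i^*X_i\preceq I,\quad \sum_iX_iX_i^*\preceq I,\tag{1}$$
with the same constraints on the $X_i'$. Pisier [Pis] proved Grothendieck's conjecture that $\mathsf{SDP}(T)/\mathsf{OPT}(T)$ is bounded. Haagerup [Haa] obtained the bound $2$, and Haagerup and Itoh [HI] gave examples with ratio $2-O(1/\log d)$.

In the *real* and *Hermitian* variants, $T$ is a real bilinear form and $A,B$ range over real or Hermitian contractions, respectively.

**Algorithmic applications.** Naor, Regev, and Vidick [NRV] turned Haagerup's theorem into an algorithm with approximation factor $1/2$. For the real and Hermitian variants they obtained $1/(2\sqrt2)$. These two variants are the ones behind the applications to robust principal component analysis [NRV] and to unentangled strategies in quantum XOR games [RV]. We know of no later improvement of either factor.

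**Hardness of approximation.** Briët, Regev, and Saket [BRS] showed that all three variants are NP-hard to approximate to within $1/2+\varepsilon$, for every constant $\varepsilon>0$. Following Guruswami et al. [GRSW], they reduce from Smooth Label Cover. Their matrices have dimension exponential in the number of labels, which itself grows rapidly with $1/\varepsilon$. Their theorem leaves open whether the factor $1/2$ can be exceeded at all. It also leaves room for an advantage as large as $1/\log\log d$.

**Our results.** We show that the attainable advantage over $1/2$ is inverse polylogarithmic. The first theorem strengthens the main result of [BRS]. Throughout, $\log$ is to base 2.

**Theorem 1.1.** *The following hold for the complex, real, and Hermitian NCG.*

1. *For every $\varepsilon\in(0,1/2]$, possibly depending on $n$, satisfiability of formulas of size $n$ reduces to approximating the NCG to within $1/2+\varepsilon$. The reduction is deterministic and takes time $n^{O(\log(1/\varepsilon))}2^{O(1/\varepsilon^2)}$.*
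2. *Unless $\mathsf{NP}\subseteq\mathsf{DTIME}(n^{O(\log\log n)})$, no polynomial-time algorithm approximates the NCG to within $1/2+1/\sqrt{\log d}$ for all large $d$.*

In the complex case this is best possible up to the exponent of the logarithm.

**Theorem 1.2.** *There is a constant $c>0$ such that every complex instance satisfies*
$$\mathsf{OPT}(T)\ge\Big(\frac12+\frac{c}{\log^2(2d)}\Big)\mathsf{SDP}(T).$$
*A randomized polynomial-time algorithm finds unitaries that attain this bound in expectation.*

The third theorem narrows the gap for the real and Hermitian variants, which is the first open question of [BRS].

**Theorem 1.3.** *The real and Hermitian NCG can be approximated to within $0.384-\varepsilon$ in time polynomial in the input size and $1/\varepsilon$. A randomized algorithm finds solutions of this expected quality in the same time.*

**Little Grothendieck.** The *Little NCG* asks for the norm of a linear map $\mathcal F$ from Euclidean space to the matrices with the trace norm. It is the special case $T(A,B)=\langle\mathcal F^*A,\mathcal F^*B\rangle$, for which $\mathsf{OPT}(T)=\|\mathcal F\|^2$ [BRS, Section 6]. Our hard instances have this form.

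**Theorem 1.4.** *Theorem 1.1 holds for the complex, real, and Hermitian Little NCG, with $1/\sqrt2$ in place of $1/2$ in both approximation factors.*

In the other direction, Theorem 1.2 gives the factor $1/\sqrt2+\Omega(1/\log^2d)$ for the complex Little NCG. For the real and Hermitian Little NCG, the factor $1/\sqrt2$ already follows by rounding with random signs and applying the sharp matrix Khintchine inequality of Chuah, Liu, and Mei [CLM, Theorem 4.1]. That argument relies on the factorization of $T$ through $\mathcal F$, so it does not cover the general forms of Theorem 1.3.

**Techniques.** The reduction in [BRS] produces a subspace that either contains a vector made of standard basis vectors or contains only spread-out vectors. We obtain such a subspace without Label Cover, as a tensor power of the subspace of locally consistent assignments to a 3SAT formula. Tensoring is a standard way to amplify hardness for multiplicative quantities (see, e.g., [Bha]). Our quantity is not evidently multiplicative. We use subadditivity of entropy together with a locality argument in the spirit of Combes and Thomas [CT]. We then apply the Clifford embedding of [BRS], preceded by the hashing of [CCF] to keep the dimension small.

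For Theorem 1.2 we start from truncation of a Gaussian projection, as used by Rietz [Rie] and by Haagerup and Musat [HM]. If this rounding cannot be improved, then the SDP solution nearly satisfies the anticommutation relations of the Haagerup–Itoh example. We show that this forces large dimension. The proof uses repeated measurement, adapting the conditioning arguments of [BaRS, BH].

Theorem 1.3 rounds by a random walk among Hermitian contractions. Random walks were used to round commutative SDPs in [ABG+, EN]. At each step we cancel the error by appending coordinates with opposite signs on the two sides, a device that goes back to Krivine [Kri]. The main point is an operator inequality showing that there is always room for these coordinates.

**Open questions.** We do not determine the exponent of $\log d$, which lies between $1/2$ and $2$. By [HI], no guarantee relative to (1) can have exponent below $1$. We also do not know whether $\mathsf P\ne\mathsf{NP}$ suffices in the second part of Theorem 1.1. For the real and Hermitian NCG, the range between $0.384$ and $1/2$ remains open.

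**Outline.** Section 2 collects notation and standard facts. Section 3 constructs the hard subspaces, and Section 4 deduces Theorems 1.1 and 1.4. Sections 5 and 6 prove Theorems 1.2 and 1.3.

## 2 Preliminaries

**Notation.** For a matrix $M$, the operator, Frobenius, and trace norms are $\|M\|$, $\|M\|_2$, and $\|M\|_1$. In dimension $d$ we set $\|M\|_{S_1}=\|M\|_1/d$. We write $[A,B]=AB-BA$ and $\{A,B\}=AB+BA$. For a random matrix, $\|M\|_{L_2}=(\mathbf E\|M\|_2^2)^{1/2}$.

To approximate to within $\alpha$ is to output a number in $[\alpha\,\mathsf{OPT},\mathsf{OPT}]$. We describe the rounding algorithms in exact arithmetic. Convex programs and matrix functions can be computed to exponentially small error, which is absorbed in $c$ and $\varepsilon$.

**Matrix inequalities.** We use three standard facts.

- *Powers–Størmer:* $\|\rho^{1/2}-\sigma^{1/2}\|_2^2\le\|\rho-\sigma\|_1$ for $\rho,\sigma\succeq0$.
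- *Golden–Thompson:* $\operatorname{Tr}e^{A+B}\le\operatorname{Tr}(e^Ae^B)$ for Hermitian $A,B$.
- *Pinsker:* let $\mathsf S$ be von Neumann entropy, with natural logarithms. If $\sigma=\sum_bp_b\sigma_b$ is a mixture of density matrices, then
$$\mathsf S(\sigma)-\sum_bp_b\mathsf S(\sigma_b)=\sum_bp_bD(\sigma_b\|\sigma)\ge\frac12\sum_bp_b\|\sigma_b-\sigma\|_1^2.\tag{2}$$

**Gap 3SAT.** Our starting point is the following form of the PCP theorem.

**Theorem 2.1** ([Fei]). *There is a constant $\theta>0$ with the following property. Consider 3CNF formulas in which each clause has three distinct variables and each variable occurs in five clauses. It is NP-hard to distinguish the satisfiable ones (YES) from those in which every assignment violates at least a $\theta$-fraction of the clauses (NO).*

We also use that bounded-degree graphs with Laplacian spectral gap $\Omega(1)$ can be constructed in polynomial time on any number of vertices (see, e.g., [Din]).

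## 3 Hardness of finding heavy coordinates in a subspace

We view a vector indexed by $W\times[m]$ as a family of *blocks* $a_v\in\mathbb R^m$, one for each $v\in W$.

**Theorem 3.1.** *Let $\eta\in(0,1/2]$. There is a $t=O(\log(1/\eta))$ with the following property. Given a formula as in Theorem 2.1 with a set $V$ of $n$ clauses, one can compute in time $n^{O(t)}$ the rational orthogonal projection onto a subspace $\mathcal H\subseteq\mathbb R^{V^t\times[7]^t}$ such that:*

- *(YES) some $a\in\mathcal H$ has a standard basis vector in every block;*
- *(NO) every $a\in\mathcal H$ satisfies $\sum_v\|a_v\|_\infty^2\le\eta^2\|a\|_2^2$.*

The NO property extends to $\mathcal H+i\mathcal H$, by applying it to real and imaginary parts.

### 3.1 The hardness reduction

Identify the satisfying assignments of each clause with $[7]$, and fix a bounded-degree expander on $V$. Let $B$ be the matrix whose rows are the following linear forms on $\mathbb R^{V\times[7]}$.

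- For each variable $x$, each pair of clauses $v\ne w$ containing it, and each bit $s$, the form
$$\sum_{i:\,i(x)=s}a_v(i)-\sum_{i:\,i(x)=s}a_w(i).$$
- For each expander edge $vw$, the form $\sum_ia_v(i)-\sum_ia_w(i)$.

Each row and column has $O(1)$ nonzero entries, all equal to $\pm1$. Hence $\|B\|^2\le\Lambda$ for a constant $\Lambda$. Each clause shares a row with at most $\Delta=O(1)$ clauses, counting itself.

On $(\mathbb R^{V\times[7]})^{\otimes t}=\mathbb R^{V^t\times[7]^t}$, let $B_j$ act as $B$ on the $j$th factor. Define
$$\mathcal H=\bigcap_{j=1}^t\ker B_j=(\ker B)^{\otimes t}.$$
The projection onto $\mathcal H$ is computable by linear algebra in time $n^{O(t)}$. Theorem 3.1 follows from the next two lemmas, taking $r=O(\log(1/\eta))$ in the second.

**Lemma 3.2** (Completeness). *In the YES case, $\mathcal H$ contains a vector all of whose blocks are standard basis vectors.*

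**Lemma 3.3** (Soundness). *There are constants $C\in\mathbb N$ and $c\in(0,1)$ such that in the NO case, if $t=Cr$ for a positive integer $r$, then every $a\in\mathcal H$ satisfies $\sum_v\|a_v\|_\infty^2\le(1-c)^r\|a\|_2^2$.*

### 3.2 Completeness

*Proof of Lemma 3.2.* A satisfying assignment gives each clause a label $L(v)\in[7]$. The vector $(e_{L(v)})_{v\in V}$ lies in $\ker B$. Take its $t$th tensor power. ∎

### 3.3 Soundness

Assume the NO case. For a vector divided into blocks, put
$$\operatorname{Ent}(a)=\sum_{v,i}a_v(i)^2\ln\frac{\|a_v\|_2^2}{a_v(i)^2}.$$
For a unit vector, this is the entropy of $i$ given $v$ when $(v,i)$ is drawn with probability $a_v(i)^2$.

**Proposition 3.4.** *There is a constant $C_1\ge1$ such that every $a\in\mathbb R^{V\times[7]}$ satisfies*
$$\|a\|_2^2\le C_1\big(\|Ba\|_2^2+\operatorname{Ent}(a)\big).$$

*Proof.* Obtain $b$ from $a$ by keeping one entry of largest magnitude in each block, so that $b_v=\phi(v)e_{L(v)}$. The entropy of a distribution is at least one minus its largest probability. Therefore $\|a-b\|_2^2\le\operatorname{Ent}(a)$.

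Let $b^L=(e_{L(v)})_v$. Give each variable the value assigned to it by the label of the first clause containing it. At least $\theta n$ clauses are violated. The label of each such clause disagrees, on some variable, with the label of the first clause containing that variable. These disagreements occur in distinct rows of $B$, so
$$\|Bb^L\|_2^2\ge\theta n=\theta\|b^L\|_2^2.$$

Let $\mu$ be the mean of $\phi$. The expander rows give $\|b-\mu b^L\|_2=O(\|Bb\|_2)$. Since $\|B\|=O(1)$, it follows that
$$\|\mu b^L\|_2\le\theta^{-1/2}\|B(\mu b^L)\|_2=O(\|Bb\|_2).$$
Thus $\|b\|_2=O(\|Bb\|_2)$, and so $\|a\|_2=O(\|Ba\|_2+\|a-b\|_2)$. ∎

Define
$$M_j=I-\frac{B_j^{\mathsf T}B_j}{\Lambda},\qquad M=\frac1t\sum_{j=1}^tM_j,\qquad c=\frac1{2C_1\Lambda}.$$
Then $0\preceq M\preceq I$, and $M$ fixes $\mathcal H$ pointwise. The next proposition shows that $M$ shrinks every vector with sparse blocks, even when the blocks have exponentially many nonzero entries.

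**Proposition 3.5.** *If each block of $b\in\mathbb R^{V^t\times[7]^t}$ has at most $e^{t/(2C_1)}$ nonzero entries, then $\|Mb\|_2^2\le(1-c)\|b\|_2^2$.*

*Proof.* Assume $\|b\|_2=1$ and draw $(\mathbf v,\mathbf i)$ with probability $b_v(i)^2$. Apply Proposition 3.4 to each slice of $b$ obtained by fixing $(v_l,i_l)$ for all $l\ne j$. Summing over the slices gives
$$1\le C_1\big(\|B_jb\|_2^2+H(\mathbf i_j\mid\mathbf v,\mathbf i_{-j})\big),$$
where $H$ is Shannon entropy. By the chain rule,
$$\sum_jH(\mathbf i_j\mid\mathbf v,\mathbf i_{-j})\le H(\mathbf i\mid\mathbf v)\le\frac t{2C_1}.$$
Hence $\frac1t\sum_j\|B_jb\|_2^2\ge1/(2C_1)$, and $\|Mb\|_2^2\le\langle b,Mb\rangle\le1-c$. ∎

*Proof of Lemma 3.3.* Let $a\in\mathcal H$. Obtain $b$ by keeping in each block $v$ one entry of largest magnitude, at position $L(v)$. Then
$$\langle a,b\rangle=\|b\|_2^2=\sum_v\|a_v\|_\infty^2.$$

We bound the number of nonzero entries in a block of $M^sb$, for $s\le r$. The $M_j$ commute, so $M^sb$ is a linear combination of at most $\binom{t+r}r$ vectors $M_{j_1}\cdots M_{j_s}b$. Suppose one of these is nonzero at $(v,i)$. Then there is a $w\in V^t$, reached from $v$ by $s$ moves with at most $\Delta$ choices each, such that $i$ agrees with $L(w)$ outside the coordinates $j_1,\dots,j_s$. So each block of $M^sb$ has at most
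$$\binom{t+r}r(7\Delta)^r\le\big(7e\Delta(C+1)\big)^r$$
nonzero entries. For a large enough constant $C$, this is at most $e^{Cr/(2C_1)}$.

Proposition 3.5 therefore applies $r$ times. Since $M$ is symmetric and fixes $a$,
$$\|b\|_2^2=\langle a,M^rb\rangle\le(1-c)^{r/2}\|a\|_2\|b\|_2.\qquad∎$$

## 4 Hardness of the non-commutative problem

The following embedding has dimension polynomial in the block length $m$.

**Lemma 4.1.** *Let $k\ge2$ be a power of two and let $m\ge1$. There is a linear map $f:\mathbb C^m\to\mathbb C^{D\times D}$, with $D=O((m+k)^42^{k/2})$ and computable in time $\operatorname{poly}(D)$, such that $\|f(e_j)\|_{S_1}=1$ for all $j$ and*
$$\|f(a)\|_{S_1}^2\le\Big(\frac12+\frac1{\sqrt{2k}}\Big)\|a\|_2^2+\frac12\|a\|_2\|a\|_\infty.$$

*Proof of Theorems 1.1 and 1.4.* Let $\Pi$ be the projection from Theorem 3.1. Put $N=n^t$ and $m=7^t$, and define
$$\mathcal F(a)=\bigoplus_{v\in V^t}f\big((\Pi a)_v\big).$$
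The $S_1$ norm of this matrix is the average of the $S_1$ norms of its $N$ blocks. In the YES case, therefore, $N\|\mathcal F\|^2\ge1$. In the NO case, Lemma 4.1 and Cauchy–Schwarz give
$$N\|\mathcal F\|^2\le\frac12+\frac1{\sqrt{2k}}+\frac\eta2.\tag{3}$$

For the real and Hermitian variants we proceed as in [BRS, Section 5.1]. Restrict $\mathcal F$ to real vectors, which include the YES witness. Then apply the maps
$$A\mapsto\begin{pmatrix}0&A\\A^*&0\end{pmatrix}\qquad\text{and}\qquad H\mapsto\begin{pmatrix}\Re H&\Im H\\-\Im H&\Re H\end{pmatrix}$$
in turn. Both are real-linear and preserve the $S_1$ norm, and the result is real symmetric. In all variants the dimension is $d\le4ND$.

For the first part of Theorem 1.1, take $\eta=\varepsilon$ and let $k$ be the least power of two exceeding $2/\varepsilon^2$. The right side of (3) is then less than $1/2+\varepsilon$.

For the second part, take $\eta=1/\log n$, so that $t=O(\log\log n)$ and $m=\operatorname{polylog}n$. Let $k$ be the least power of two with $k\ge4t\log n$. For large $n$ we have $d\le2^k=n^{O(\log\log n)}$. Since $\eta=o(1/\sqrt k)$, we also have
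$$\frac1{\sqrt{2k}}+\frac\eta2<\frac1{\sqrt k}\le\frac1{\sqrt{\log d}}.$$

Theorem 1.1 now follows from $\mathsf{OPT}(T)=\|\mathcal F\|^2$. Theorem 1.4 follows from $\sqrt{1/2+x}\le1/\sqrt2+x$. ∎

*Proof of Lemma 4.1.* Let $\Gamma_1,\dots,\Gamma_k$ be the usual anticommuting tensor products of Pauli matrices, of dimension $2^{k/2}$. Put $\Gamma(z)=\sum_lz_l\Gamma_l$. Squaring the formula in [BRS, Lemma 5.2] gives
$$\|\Gamma(z)\|_{S_1}^2=\frac12\Big(\|z\|_2^2+\Big|\sum_lz_l^2\Big|\Big)\qquad(z\in\mathbb C^k).\tag{4}$$

Let the pairs $(h_j,\omega_j)$, $j\in[m]$, be 4-wise independent and uniform on $[k]\times\{\pm1,\pm i\}$. Polynomials of degree at most three over a field of characteristic two provide a uniform sample space of size $O((m+k)^4)$. Put $z=\sum_ja_j\omega_je_{h_j}$, and let $f(a)$ be the direct sum of the matrices $\Gamma(z)$ over the sample space.

Each $f(e_j)$ is unitary, so it has norm $1$. For general $a$ we have $\mathbf E\|z\|_2^2=\|a\|_2^2$ and
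$$\sum_lz_l^2=\sum_ja_j^2\omega_j^2+2\sum_{j<j'}a_ja_{j'}\omega_j\omega_{j'}\mathbf 1[h_j=h_{j'}].$$
The terms on the right are orthogonal, by 4-wise independence. Hence
$$\mathbf E\Big|\sum_lz_l^2\Big|^2\le\|a\|_2^2\|a\|_\infty^2+\frac2k\|a\|_2^4.$$
The lemma follows from (4) and Jensen's inequality. ∎

## 5 Rounding beyond one half

In this section we prove Theorem 1.2. Given $\rho_1,\rho_2\succeq0$ with $\operatorname{Tr}\rho_1+\operatorname{Tr}\rho_2=1$, write
$$\|A\|_\rho^2=\operatorname{Tr}(\rho_1A^*A)+\operatorname{Tr}(\rho_2AA^*).$$

**Lemma 5.1.** *Suppose the $d\times d$ matrices $X_i$ satisfy $\sum_iX_i^*X_i=\sum_iX_iX_i^*=I$. Let $Z=\sum_iz_iX_i$, where the $z_i$ are independent standard complex Gaussians. Then, for an absolute constant $c>0$,*
$$\mathbf E\min_{\|A\|\le1}\|\sqrt2Z-A\|_\rho^2\le\frac12-\frac c{\log^2(2d)}.$$

*Proof of Theorem 1.2.* Normalize so that $\mathsf{SDP}(T)=1$, and take an optimal solution of (1). We may assume its constraints are equalities. Indeed, the slacks $R_1=I-\sum X_i^*X_i$ and $R_2=I-\sum X_iX_i^*$ have the same trace. If it is nonzero, append the matrices $R_2^{1/2}e_ae_b^{\mathsf T}R_1^{1/2}/\sqrt{\operatorname{Tr}R_1}$, for $a,b\in[d]$, each paired with zero on the other side. Do the same for the $X_i'$.

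Program (1) is strictly feasible. Duality therefore gives positive semidefinite $\rho_1,\rho_2,\rho_1',\rho_2'$, of total trace $2$, such that
$$Q(A,B):=\tfrac12\|A\|_\rho^2+\tfrac12\|B\|_{\rho'}^2-\Re T(A,B)\ge0\quad\text{for all }A,B.$$
Each of the pairs $\rho,\rho'$ has total trace $1$, since otherwise replacing them by $\lambda\rho,\rho'/\lambda$ would lower the dual value.

We have $\sum_iQ(X_i,X_i')=0$. So $(Z,Z')=\sum_iz_i(X_i,X_i')$ lies in the kernel of the positive semidefinite form $Q$. Also $Q(A,B)\le\|A\|_\rho^2+\|B\|_{\rho'}^2$, because $Q(A,-B)\ge0$. Consequently
$$Q(A,B)=Q\Big(A-\frac Z{\sqrt2},B-\frac{Z'}{\sqrt2}\Big)\le\Big\|A-\frac Z{\sqrt2}\Big\|_\rho^2+\Big\|B-\frac{Z'}{\sqrt2}\Big\|_{\rho'}^2.$$
This rearranges to
$$2\Re T(A,B)\ge\|Z\|_\rho^2-\|\sqrt2Z-A\|_\rho^2+\|Z'\|_{\rho'}^2-\|\sqrt2Z'-B\|_{\rho'}^2.$$

The algorithm samples $z$ and finds, by convex programming, contractions $A,B$ that minimize the two distances. We have $\mathbf E\|Z\|_\rho^2=\mathbf E\|Z'\|_{\rho'}^2=1$, so Lemma 5.1 gives $\mathbf E\,\Re T(A,B)\ge1/2+c/\log^2(2d)$. Maximizing over $A$ and then over $B$, by polar decomposition, makes both unitary without loss. ∎

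It remains to prove Lemma 5.1. Wick's formula gives $\mathbf E(Z^*Z)^2=\mathbf E(ZZ^*)^2=2I$. Hence
$$Y:=Z^*Z-I=\sum_{i,j}(\bar z_iz_j-\delta_{ij})X_i^*X_j\tag{5}$$
satisfies $\mathbf EY^2=I$. The scalar coefficients in (5) are orthonormal.

We also have $\mathbf E(Z^*Z)^4\preceq24I$, and likewise for $ZZ^*$, because each of the 24 Wick terms is a contraction. To see this, read a term from right to left. The first occurrence of an index applies one of the isometries $v\mapsto\sum_iX_iv\otimes e_i$ and $v\mapsto\sum_iX_i^*v\otimes e_i$. The second occurrence applies the adjoint of one of them.

Lemma 5.1 is immediate from the following two propositions.

**Proposition 5.2.** *Suppose the expectation in Lemma 5.1 is at least $1/2-\delta$, where $0<\delta\le1$. After possibly replacing every $X_i$ by $X_i^*$, there are a Hermitian matrix $\xi$ with $\|\xi\|_2=1$ and a Hermitian unitary $U=U(z)$ such that*
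$$\|(U-Y)\xi\|_{L_2}\le\tau,\qquad\|[U,\xi]\|_{L_2}\le\tau,\qquad\|[U',U\xi]\|_{L_2}\le\tau,\tag{6}$$
*where $U'$ is an independent copy of $U$ and $\tau=O(\delta^{1/4})$.*

**Proposition 5.3.** *If such $\xi$ and $U$ satisfy (6), then $\tau=\Omega(1/\sqrt{\log(2d)})$.*

### 5.1 Structure of solutions that are hard to round

*Proof of Proposition 5.2.* Passing to adjoints if needed, assume $\operatorname{Tr}\rho_1\ge1/2$. Put
$$G=\begin{pmatrix}0&Z\\Z^*&0\end{pmatrix},\qquad\rho=\begin{pmatrix}\rho_2&0\\0&\rho_1\end{pmatrix}.$$
A Hermitian matrix $M$ with upper right block $M_{12}$ satisfies $\operatorname{Tr}\rho M^2\ge\|M_{12}\|_\rho^2$. So every Hermitian contraction $A=A(z)$ of size $2d$ satisfies
$$\mathbf E\operatorname{Tr}\rho(\sqrt2G-A)^2\ge\tfrac12-\delta.\tag{7}$$

*Step 1: the spectrum of $G$.* Let $A$ be $\sqrt2G$ with its eigenvalues truncated to $[-1,1]$, and let $W=\sqrt2G-A$. Define
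$$D(\lambda)=\lambda^4/4-(\sqrt2|\lambda|-1)_+^2.$$
Since $\mathbf EG^4=2I$, inequality (7) gives $\mathbf E\operatorname{Tr}\rho D(G)\le\delta$. We have $D(\lambda)=\lambda^4/4$ for $|\lambda|\le1/\sqrt2$, and $D(\lambda)\ge\lambda^2(|\lambda|-\sqrt2)^2/4$ otherwise.

Let $P$ be the spectral projection of $G$ onto $\{|\lambda|>1/2\}$. Put $V=\operatorname{sgn}(G)P$ and $\hat U=2P-I$. The bounds on $D$ give, eigenvalue by eigenvalue,
$$(W-V)^2=(|W|-P)^2\preceq64\,D(G),$$
$$(G^3-2G)^2+(G^2-I-\hat U)^2\preceq O(1)\,D(G)^{1/2}(I+G^4).$$
By Cauchy–Schwarz and $\mathbf EG^8\preceq24I$, the second line implies
$$\|(G^3-2G)\rho^{1/2}\|_{L_2}+\|(G^2-I-\hat U)\rho^{1/2}\|_{L_2}=O(\delta^{1/4}).\tag{8}$$

*Step 2: $\rho$ nearly commutes with $\hat U$.* Let $x=\{\rho,W\}$ and $H=\operatorname{sgn}(i[A,x])$. Apply (7) to
$$e^{isH}Ae^{-isH}=A+is[H,A]+O(s^2).$$
Since $\mathbf E\operatorname{Tr}\rho W^2\le1/2$ and $\mathbf E\|x\|_1\le2$, we obtain
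$$\tfrac12-s\,\mathbf E\|[A,x]\|_1+O(s^2)\ge\tfrac12-\delta.$$
Taking $s=\sqrt\delta$ gives $\mathbf E\|[A,x]\|_1=O(\sqrt\delta)$.

Let $P^\perp=I-P$ and $\Theta=P^\perp\rho P$. Using $P^\perp W=0$ and $WA=|W|$, we get
$$P^\perp[A,x]P=P^\perp A\rho W-P^\perp\rho|W|=(AP^\perp)\Theta V-\Theta+R.$$
Here $\mathbf E\|R\|_1\le2\|(W-V)\rho^{1/2}\|_{L_2}=O(\sqrt\delta)$, by Step 1. Since $\|AP^\perp\|\le1/\sqrt2$, it follows that $\mathbf E\|\Theta\|_1=O(\sqrt\delta)$.

Now $\hat U\rho\hat U-\rho=-2(\Theta+\Theta^*)$, so the Powers–Størmer inequality yields
$$\|[\hat U,\rho^{1/2}]\|_{L_2}=O(\delta^{1/4}).\tag{9}$$

*Step 3: independent copies nearly commute.* The matrix $\hat U$ is an even function of $G$, so it is block diagonal. Let $U$ be its lower block and put $\xi=(\rho_1/\operatorname{Tr}\rho_1)^{1/2}$. Write $\approx$ for equality up to $O(\delta^{1/4})$ in $L_2$. By (8), (9), and taking adjoints,
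$$Y\xi\approx U\xi\approx\xi U\approx\xi Y,\qquad(ZZ^*Z-2Z)\xi\approx0.\tag{10}$$
This gives the first two bounds in (6).

We use $\approx$ for arrays of matrices too, with squared Frobenius norms summed over all indices. Multiplying an array on either side by $X_i$ or $X_i^*$, where $i$ is a new index, preserves its norm. By (5) and (10), $X_i^*X_j\xi\approx\xi X_i^*X_j$. Moreover,
$$ZZ^*Z-2Z=\sum_{i,j,k}(z_i\bar z_jz_k-\delta_{ij}z_k-\delta_{jk}z_i)X_iX_j^*X_k,$$
and so Wick's formula gives
$$\|(ZZ^*Z-2Z)\xi\|_{L_2}^2=\frac12\sum_{i,j,k}\|(X_iX_j^*X_k+X_kX_j^*X_i)\xi\|_2^2.$$
Thus $X_iX_j^*X_k\xi\approx-X_kX_j^*X_i\xi$. Using this relation and its adjoint,
$$X_i^*X_jX_k^*X_l\xi\approx-X_i^*X_lX_k^*X_j\xi\approx-\xi X_i^*X_lX_k^*X_j\approx\xi X_k^*X_lX_i^*X_j\approx X_k^*X_lX_i^*X_j\xi.$$
By (5), this says that $YY'\xi\approx Y'Y\xi$, where $(U',Y')$ is an independent copy of $(U,Y)$.

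Since $\mathbf EY^2=I$, multiplying by $Y$ preserves the $L_2$ norm of any matrix independent of $Y$. The same holds for $Y'$. Hence
$$U'U\xi\approx U'\xi U\approx Y'\xi U\approx Y'Y\xi\approx YY'\xi\approx Y\xi U'\approx U\xi U',$$
which is the third bound in (6). ∎

### 5.2 The dimension bound

*Proof of Proposition 5.3.* We first claim that there is an absolute constant $c_0>0$ such that, for every fixed $K$ with $\|K\|_2=1$, the variable $q=\operatorname{Tr}(K^*YK)$ satisfies
$$\mathbf E\big||q|-1\big|\ge c_0.\tag{11}$$
After a unitary change of variables, $q=\sum_i\lambda_i(|z_i|^2-1)$ with real $\lambda_i$, and $\mathbf Eq^2\le1$. Therefore $\mathbf Eq^8=O(1)$ and
$$\mathbf Eq^4=3(\mathbf Eq^2)^2+6\sum_i\lambda_i^4\ge3(\mathbf Eq^2)^2.$$
Both $|q^2-1|$ and $|q^4-1|$ are $O\big(\big||q|-1\big|^{1/2}(1+q^4)\big)$. If the left side of (11) were small, Cauchy–Schwarz would put both $\mathbf Eq^2$ and $\mathbf Eq^4$ near $1$. This contradicts the last display and proves (11).

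We now construct a $K$ for which the left side of (11) is small. Let $U_1,U_2,\dots$ be copies of $U$, independent of each other and of $z$. For $b\in\{\pm1\}^j$ put
$$K_b=\frac{I+b_jU_j}2\cdots\frac{I+b_1U_1}2\,\xi=2^{-j}\sum_{S\subseteq[j]}\Big(\prod_{l\in S}b_l\Big)U_S\xi,$$
where $U_S$ is the correspondingly ordered product. Draw $b$ with probability $\|K_b\|_2^2$ and let $K=K_b/\|K_b\|_2$. This describes the state $\xi$ after $j$ successive measurements.

*The measurements cause little disturbance.* The map $\Phi(M)=\mathbf E\,UMU$ is a self-adjoint contraction for the Frobenius inner product. Since $1-\lambda^s\le s(1-\lambda)$ on $[-1,1]$ for integers $s\ge0$, every fixed $M$ satisfies
$$\mathbf E\|[U_S,M]\|_2^2=2\langle M,M-\Phi^{|S|}M\rangle\le|S|\,\mathbf E\|[U_1,M]\|_2^2.$$
Apply this with $M=\xi$ and, conditionally on $U$, with $M=U\xi$. By (6), both $[U_S,\xi]$ and $[U_S,U\xi]$ have $L_2$ norm at most $\sqrt j\,\tau$. Now use the identities
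$$[U,U_S\xi]=U[U_S,\xi]-[U_S,U\xi]+U_S[U,\xi],$$
$$(U-Y)U_S\xi=(U-Y)\xi U_S+(U-Y)[U_S,\xi],$$
together with $\mathbf E(U-Y)^2\preceq4I$. Parseval's identity in $b$ gives
$$\|[U,K]\|_{L_2}\le(2\sqrt j+1)\tau,\qquad\|(U-Y)K\|_{L_2}\le(2\sqrt j+1)\tau.\tag{12}$$

*Some measurement reveals little.* Let $s_j=\mathbf E\,\mathsf S(K^*K)\in[0,\ln d]$. One further measurement, with $U$, splits $\sigma=K^*K$ into the two parts $p_\pm\sigma_\pm=K^*(I\pm U)K/2$. Put
$$\gamma=\sum_\pm\pm p_\pm\operatorname{Tr}U(\sigma_\pm-\sigma)=\operatorname{Tr}(K^*UKU)-\operatorname{Tr}(K^*UK)\operatorname{Tr}(K^*KU).$$
By (2), $s_j-s_{j+1}\ge\mathbf E\gamma^2/2$. So for every integer $J\ge1$ there is a $j<J$ with $\mathbf E\gamma^2\le2\ln d/J$. Fix this $j$.

Let $\alpha=\operatorname{Tr}(K^*UK)\in[-1,1]$ and $e=\|[U,K]\|_2\le2$. Then $\operatorname{Tr}(K^*UKU)=1-e^2/2$ and $|\operatorname{Tr}(K^*KU)-\alpha|\le e$. Hence
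$$1-|\alpha|\le1-\alpha^2\le\gamma+2e.$$
Also $|q-\alpha|\le\|(U-Y)K\|_2$. Since $K$ is independent of $z$, inequalities (11) and (12) give
$$c_0\le\mathbf E\big||q|-1\big|\le\sqrt{2\ln d/J}+3(2\sqrt J+1)\tau.$$
Choose $J=\lceil8\ln(2d)/c_0^2\rceil$. ∎

## 6 The real and Hermitian variants

Here we prove Theorem 1.3. Taking the real part of the upper right block maps the Hermitian contractions of size $2d$ onto the real contractions of size $d$. It therefore suffices to treat a real bilinear form $T$ on Hermitian matrices. In this section all matrices in (1) are Hermitian.

Put
$$\kappa=0.384,\qquad r(x)=\frac1{1+0.3x^2},\qquad u(x)=\sqrt\kappa\,(1-x^2)\,r(x).$$
A *state* is a tuple $(A,B,(X_i),(Y_i))$ of Hermitian matrices, with $\|A\|,\|B\|<1$ and $i\le m=2d^2$. Its *value* is $T(A,B)+\sum_iT(X_i,Y_i)$. Its first *load* is
$$S=\sum_iZ_i^2,\qquad Z_i=u(A)^{-1/2}X_i\,u(A)^{-1/2}.$$
Its second load is defined in the same way from $B$ and the $Y_i$. For a step size $s$, let $\varphi(S)=s\ln\operatorname{Tr}e^{S/s}$, so that $\|S\|\le\varphi(S)\le\|S\|+s\ln d$. The notation $O_d(\cdot)$ hides factors polynomial in $d$.

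**Lemma 6.1.** *Let $s\le1/\operatorname{poly}(d)$ be small enough, and consider a state whose loads both have norm at most $1$. Given uniform signs $\epsilon\in\{\pm1\}^m$, one can efficiently compute a new state such that:*

1. *$A^+=A+s\sum_i\epsilon_iX_i$ and $B^+=B+s\sum_i\epsilon_iY_i$;*
2. *the expected value is unchanged;*
3. *each load satisfies $|\varphi(S^+)-\varphi(S)|=O_d(s^2)$ and $\mathbf E\varphi(S^+)\le\varphi(S)+O_d(s^3)$.*

The number of pairs $(X_i,Y_i)$ can always be reduced to $m$. They lie in a real space of dimension $m$, so an orthogonal transformation of the index $i$ makes all but $m$ of them zero. This preserves the value and both loads.

*Proof of Theorem 1.3.* Normalize so that $\mathsf{SDP}(T)=1$, and let $\delta=\varepsilon/3$. Start from $A=B=0$ and an optimal SDP solution scaled by $\sqrt{\kappa(1-\delta)}$. The value is $\kappa(1-\delta)$, and both loads have norm at most $1-\delta$. Apply Lemma 6.1 for $n_0=\lceil d/(\delta s^2)\rceil$ steps, freezing the state if the norm of a load ever exceeds $1$.

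For each load, the accumulated conditional drift of $\varphi$ is at most $O_d(s/\delta)$. Its martingale part has variance $O_d(s^2/\delta)$. By Doob's maximal inequality, for a suitable $s=1/\operatorname{poly}(d,1/\delta)$ the walk freezes with probability at most $\delta$.

An unfrozen step increases $\|A\|_2^2$ by $s^2\sum_i\|X_i\|_2^2$ in expectation, while $\|A\|_2^2\le d$ throughout. The same holds for $B$. So at a uniformly random time in $\{0,\dots,n_0-1\}$,
$$\mathbf E\Big[\mathbf 1_{\text{unfrozen}}\sum_i\big(\|X_i\|_2^2+\|Y_i\|_2^2\big)\Big]\le2\delta.$$
By the normalization,
$$\Big|\sum_iT(X_i,Y_i)\Big|\le\Big\|\sum_iX_i^2\Big\|^{1/2}\Big\|\sum_iY_i^2\Big\|^{1/2}.$$
Thus unfrozen states contribute at most $\delta$ to the expectation of the left side. In a frozen state the loads have norm at most $2$, so $\|\sum_iX_i^2\|\le2\kappa<1$, and likewise for the $Y_i$. Frozen states therefore also contribute at most $\delta$.

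Output $(A,B)$ at the random time. The expected value of the state is still $\kappa(1-\delta)$, so
$$\mathbf E\,T(A,B)\ge\kappa(1-\delta)-2\delta\ge\kappa-\varepsilon.$$
Letting $\varepsilon\to0$ shows $\kappa\,\mathsf{SDP}(T)\le\mathsf{OPT}(T)\le\mathsf{SDP}(T)$. So the optimum can also be approximated deterministically. ∎

We turn to Lemma 6.1. Fix $A$ with $\|A\|<1$, and write $P=u(A)$ and $Z^A=P^{1/2}ZP^{1/2}$. For Hermitian $Z$ and small $s\|Z\|$,
$$P^{-1/2}u(A+sZ^A)P^{-1/2}=I+sK(Z)+s^2N(Z)+O(s^3\|Z\|^3).\tag{13}$$
In an eigenbasis of $A$, with $u[\cdots]$ denoting divided differences,
$$K(Z)_{ab}=u[\lambda_a,\lambda_b]Z_{ab},\qquad N(Z)_{ac}=\sum_bu[\lambda_a,\lambda_b,\lambda_c]\,u(\lambda_b)Z_{ab}Z_{bc}.$$
The constant in (13) does not depend on $A$, and similarly $\|K(Z)\|=O(\|Z\|)$ and $\|N(Z)\|=O(\|Z\|^2)$. To see this, write $u$ as a constant plus two resolvents with non-real poles, and expand these in Neumann series. The outer factors $P^{1/2}$ commute with the resolvents of $A$ and cancel the factors $P^{-1/2}$.

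**Proposition 6.2.** *For Hermitian $Z_1,\dots,Z_m$,*
$$\sum_j\big(K(Z_j)^2-2N(Z_j)\big)\preceq\Big\|\sum_jZ_j^2\Big\|\,I.$$

*Proof.* Direct computation gives
$$u[\lambda,\mu]=-1.3\sqrt\kappa\,(\lambda+\mu)\,r(\lambda)r(\mu),$$
$$u[\lambda,\mu,\nu]=-1.3\sqrt\kappa\,\big(1-0.3(\lambda\mu+\mu\nu+\lambda\nu)\big)\,r(\lambda)r(\mu)r(\nu).$$
Put $t=\mu^2\in[0,1]$ and $g=0.7+0.6t$. Then
$$u[\lambda,\mu]\,u[\mu,\nu]-2u(\mu)\,u[\lambda,\mu,\nu]=1.3\kappa\,r(\lambda)r(\nu)\begin{pmatrix}1&\lambda\end{pmatrix}R_\mu\begin{pmatrix}1\\\nu\end{pmatrix},$$
where
$$R_\mu=r(\mu)^2\begin{pmatrix}2-0.7t&\mu g\\\mu g&g\end{pmatrix}.$$
We have $R_\mu\preceq\operatorname{diag}(2,1.25)$. Indeed, the difference is $r(\mu)^2$ times
$$\begin{pmatrix}t(1.9+0.18t)&-\mu g\\-\mu g&0.55+0.15t+0.1125t^2\end{pmatrix},$$
which has nonnegative diagonal and determinant $t(1-t)(0.555+0.099t-0.02025t^2)\ge0$.

Let $E_\mu$ be the spectral projections of $A$. Since $ZE_\mu Z\succeq0$,
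$$\begin{aligned}K(Z)^2-2N(Z)&=1.3\kappa\sum_\mu r(A)\begin{pmatrix}I&A\end{pmatrix}(R_\mu\otimes ZE_\mu Z)\begin{pmatrix}I\\A\end{pmatrix}r(A)\\&\preceq1.3\kappa\,r(A)\big(2Z^2+1.25\,AZ^2A\big)r(A).\end{aligned}$$
Sum over $Z=Z_j$ and bound $\sum_jZ_j^2$ by its norm. The claim then follows from
$$(1+0.3x^2)^2-1.3\kappa\,(2+1.25x^2)=(0.04-0.3x^2)^2\ge0.\qquad∎$$

*Proof of Lemma 6.1.* Let $K=K(\sum_j\epsilon_jZ_j)$ and $N=N(\sum_j\epsilon_jZ_j)$, and put $D_i=\frac12\{K,Z_i\}^A$. Define $D_i'$ in the same way from $B$ and the $Y_i$. Update $A$ and $B$ as in item 1. Replace the pairs $(X_i,Y_i)$ by the $2m$ pairs
$$\big(\sqrt{1-s^2}\,X_i+sD_i,\ \sqrt{1-s^2}\,Y_i+sD_i'\big)\qquad\text{and}\qquad(sD_i,\,-sD_i'),$$
and then reduce their number to $m$. By (13), $u(A^+)\succ0$, which means $\|A^+\|<1$. The same holds for $B^+$.

In the new value the terms $s^2T(D_i,D_i')$ cancel, and the terms linear in $\epsilon$ have mean zero. The loss of $s^2\sum_iT(X_i,Y_i)$ equals the expected gain in $T(A,B)$. This proves item 2.

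For item 3, let $F$ be the inverse square root of the left side of (13), taken at $Z=\sum_j\epsilon_jZ_j$. Then
$$F=I-\tfrac s2K+s^2\big(\tfrac38K^2-\tfrac12N\big)+O_d(s^3).$$
By polar decomposition, $u(A^+)^{-1/2}P^{1/2}$ is a unitary times $F$. So, up to conjugation by that unitary, the normalized matrices of the two families are
$$F\Big(\sqrt{1-s^2}\,Z_i+\tfrac s2\{K,Z_i\}\Big)F=Z_i+s^2\Big(\{L,Z_i\}-\tfrac14KZ_iK-\tfrac12Z_i\Big)+O_d(s^3),$$
$$\tfrac s2F\{K,Z_i\}F=\tfrac s2\{K,Z_i\}+O_d(s^2),$$
where $L=K^2/8-N/2$. When we square and sum, the terms $KZ_iKZ_i+Z_iKZ_iK$ from the two families cancel. Hence $S^+$ is unitarily equivalent to $S+s^2\Xi+O_d(s^3)$, where
$$\Xi=\{L,S\}+\tfrac14KSK+\sum_iZ_i\big(\tfrac12K^2-N\big)Z_i-S.$$
In particular $|\varphi(S^+)-\varphi(S)|=O_d(s^2)$.

Let $\sigma=e^{S/s}/\operatorname{Tr}e^{S/s}$. The Golden–Thompson inequality gives
$$\varphi(S^+)\le\varphi(S)+s^2\operatorname{Tr}\sigma\Xi+O_d(s^3).$$
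Put $\lambda=\|S\|\le1$. Since $\varphi(S)=\operatorname{Tr}\sigma S+s\,\mathsf S(\sigma)$, the positive semidefinite matrix $\sigma(\lambda I-S)$ has trace at most $s\ln d$. We may thus replace $\sigma S$ by $\lambda\sigma$ at a cost of $O_d(s)$.

By Proposition 6.2, $M:=\mathbf E(K^2/2-N)\preceq(\lambda/2)I$. Using also $KSK\preceq\lambda K^2$, we obtain
$$\mathbf E\operatorname{Tr}\sigma\Xi\le\lambda\operatorname{Tr}\sigma M+\frac\lambda2\operatorname{Tr}\sigma S-\lambda+O_d(s)\le\lambda^2-\lambda+O_d(s).$$
Since $\lambda\le1$, item 3 follows. ∎

## References

[ABG+] S. Abbasi-Zadeh, N. Bansal, G. Guruganesh, A. Nikolov, R. Schwartz, and M. Singh. Sticky Brownian rounding and its applications to constraint satisfaction problems. *SODA*, 2020.

[BaRS] B. Barak, P. Raghavendra, and D. Steurer. Rounding semidefinite programming hierarchies via global correlation. *FOCS*, 2011.

[Bha] V. Bhattiprolu. Inapproximability of L1→L2 subspace distortion. arXiv:2611.22531.

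[BH] F. Brandão and A. Harrow. Quantum de Finetti theorems under local measurements with applications. *STOC*, 2013.

[BRS] J. Briët, O. Regev, and R. Saket. Tight hardness of the non-commutative Grothendieck problem. *Theory of Computing* 13(15), 2017. arXiv:1412.4413.

[CCF] M. Charikar, K. Chen, and M. Farach-Colton. Finding frequent items in data streams. *ICALP*, 2002.

[CLM] C. Y. Chuah, Z.-C. Liu, and T. Mei. Sharp operator Khintchine inequality and $Z_2$ property. arXiv:2503.03187.

[CT] J.-M. Combes and L. Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators. *Comm. Math. Phys.* 34, 1973.

[Din] I. Dinur. The PCP theorem by gap amplification. *J. ACM* 54(3), 2007.

[EN] R. Eldan and A. Naor. Krivine diffusions attain the Goemans–Williamson approximation ratio. Preprint, 2019.

[Fei] U. Feige. A threshold of $\ln n$ for approximating set cover. *J. ACM* 45(4), 1998.

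[GRSW] V. Guruswami, P. Raghavendra, R. Saket, and Y. Wu. Bypassing UGC from some optimal geometric inapproximability results. *ACM Trans. Algorithms* 12(1), 2016.

[Haa] U. Haagerup. The Grothendieck inequality for bilinear forms on $C^*$-algebras. *Adv. Math.* 56, 1985.

[HI] U. Haagerup and T. Itoh. Grothendieck type norms for bilinear forms on $C^*$-algebras. *J. Operator Theory* 34, 1995.

[HM] U. Haagerup and M. Musat. On the best constants in noncommutative Khintchine-type inequalities. *J. Funct. Anal.* 250, 2007.

[Kri] J.-L. Krivine. Constantes de Grothendieck et fonctions de type positif sur les sphères. *Adv. Math.* 31, 1979.

[NRV] A. Naor, O. Regev, and T. Vidick. Efficient rounding for the noncommutative Grothendieck inequality. *Theory of Computing* 10(11), 2014.

[Pis] G. Pisier. Grothendieck's theorem for noncommutative $C^*$-algebras, with an appendix on Grothendieck's constants. *J. Funct. Anal.* 29, 1978.

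[RV] O. Regev and T. Vidick. Quantum XOR games. *ACM Trans. Comput. Theory* 7(4), 2015.

[Rie] R. Rietz. A proof of the Grothendieck inequality. *Israel J. Math.* 19, 1974.
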